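# Isomorphisms of analytic quotients: rigidity without large cardinals, and a counterexample to the rigidity conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Ideals on $\mathbb N$ are assumed to be proper and to contain the ideal $\mathrm{Fin}$ of finite sets. For unital C\*-algebras $A_n$ and an ideal $I$, put
$$c_I=\Big\{a\in\prod A_n:\lim_{n\to I}\|a_n\|=0\Big\},\qquad A_I=\prod A_n\big/c_I .$$
The set $\mathrm{Ball}(A)=\prod (A_n)_{\le1}$ carries the product of the norm topologies. When the $A_n$ are matrix algebras, $\prod A_n$ is an FDD-algebra and this is the strong operator topology. A *lifting* of $\Phi:A_I\to B_J$ is a map $f$ with $[f(a)]=\Phi[a]$.

A *grid* is a product $D=\prod D_n$, where $D_n$ is a finite or countable $2^{-n}$-dense subset of $(A_n)_{\le1}$ with the discrete topology. Every element of $\mathrm{Ball}(A)$ equals an element of $D$ modulo $c_{\mathrm{Fin}}$.

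### Previous results

Assuming a measurable cardinal, Farah and Shelah [FS] forced that all isomorphisms $\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$ between Borel quotients have continuous liftings. From a proper class of Woodin cardinals they obtained this for universally Baire ideals.

Ghasemi's main theorem [Gh, Theorem 2.2] also assumes a measurable cardinal. Its parts (1) and (2) extend the Borel result to quotients of FDD-algebras. Its parts (3) and (4) assert that over analytic P-ideals there are \*-homomorphism liftings. Both papers leave open whether the measurable cardinal can be removed.

Later results from forcing axioms need no large cardinals, but they restrict the ideals. Farah's lifting theorem [F2] covers the countably 80-determined ideals, which by [Kw] form a proper subclass of the $F_{\sigma\delta}$ ideals. Reduced products of C\*-algebras and of metric spaces over $\mathrm{Fin}$ are treated in [MV, DV].

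Farah's *rigidity conjecture* says that under PFA every isomorphism between Borel quotients of $\mathcal P(\mathbb N)$ lifts to a Boolean homomorphism. Its ZFC half, (RC2) in [FS], says this for isomorphisms that have a continuous lifting. (RC2) was proved for nonpathological analytic P-ideals by Farah [F1] and for Fubini ideals by Kanovei and Reeken [KR]. To my knowledge the general case has remained open; see [FGVV].

### New results

**Theorem A.** *Every model of ZFC has a forcing extension in which the following holds. Let $I,J$ be analytic ideals, and let $A_n,B_n$ be separable unital C\*-algebras without nontrivial central projections. Then every isomorphism $A_I\to B_J$ has a Borel lifting on $\mathrm{Ball}(A)$ and a continuous lifting on every grid. Also, every isomorphism $\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$ has a continuous lifting.*

This improves Ghasemi's (1) and (2) in three ways:

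- the measurable cardinal is removed;
- Borel ideals are replaced by analytic ideals;
- matrix algebras are replaced by a class that includes all simple separable unital C\*-algebras.

The argument in [Gh, Lemma 4.5] produces continuity on a grid, and we use continuity in the same sense. Theorem A does not claim continuity on the whole ball.

Call $J$ *weakly Fubini* if the following holds for all Borel sets $Z_n$ in a standard probability space $(\Omega,\mu)$: if $\{n:\zeta\in Z_n\}\in J$ for every $\zeta\in\Omega$, then $\lim_{n\to J}\mu(Z_n)=0$. This class contains the nonpathological analytic P-ideals and the nonpathological $F_\sigma$ ideals (see §4). It also contains the Fubini ideals of [KR], such as $\mathrm{Fin}\otimes\mathrm{Fin}$.

**Theorem B (ZFC).** *Let $J$ be analytic and weakly Fubini. Suppose that an isomorphism $\Phi:\prod M_{k(n)}/c_I\to\prod M_{l(m)}/c_J$ has a Borel lifting. Then there are*

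- *a Rudin–Keisler isomorphism, that is, a bijection $h:\mathbb N\setminus C\to\mathbb N\setminus C'$ with $C\in J$, $C'\in I$ and $M\in I\iff h^{-1}[M]\in J$, and*
- *unitaries $u_m:\mathbb C^{k(h(m))}\to\mathbb C^{l(m)}$ for $m\notin C$,*

*such that the \*-homomorphism $a\mapsto(u_ma_{h(m)}u_m^*)_m$, taken to be $0$ on $C$, lifts $\Phi$.*

So in the model of Theorem A, the conclusions of Ghasemi's (3) and (4) hold whenever $I,J$ are analytic and one of them is weakly Fubini. Neither ideal has to be a P-ideal. The next theorem shows that the Fubini hypothesis cannot be dropped.

**Theorem C (ZFC).** *There are $F_\sigma$ P-ideals $I,J$ and an isomorphism $\Phi:\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$ such that:*

1. *$\Phi$ is lifted by a homeomorphism of $\mathcal P(\mathbb N)$;*
2. *$I$ and $J$ are not Rudin–Keisler isomorphic;*
3. *$\Phi$ has no homomorphism lifting, and the induced isomorphism $\ell_\infty/c_I\to\ell_\infty/c_J$ has a Borel lifting but no \*-homomorphism lifting.*

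*Moreover, $\ell_\infty/c_{I\oplus J}$ has an automorphism with no \*-homomorphism lifting.*

Hence (RC2) is false, and the conclusion of the rigidity conjecture fails in ZFC. Since $\ell_\infty$ is an FDD-algebra, **parts (3) and (4) of [Gh, Theorem 2.2] are false as stated**. The proof of [Gh, Lemma 4.5] treats errors lying in $c_J$ as compact operators. No result of [Gh] is used below.

## 2. Analytic graphs

In §§2–3, $\Phi:A_I\to B_J$ is an isomorphism between algebras as in Theorem A. We write $\forall^*$ for "for comeager many". We use the following standard facts; the first three are in [Ke].

- Analytic sets have the Baire property, and the class of analytic sets is closed under $\forall^*$ (Novikov).
- Analytic relations have uniformizations that are Baire measurable and universally measurable (Jankov–von Neumann).
- Declaring countably many closed subsets of a Polish space to be open gives a Polish topology with the same Borel sets.
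- For every analytic ideal there is a partition of $\mathbb N$ into finite intervals, no infinite union of which is in the ideal (Jalali-Naini and Talagrand; see [F1, §3.10]).

Let $P_M$ be the central projection given by $M\subseteq\mathbb N$. Every projection of $A_I$ lifts to a sequence of projections $(p_n)$. If $p_n\ne0,1$, then $p_n$ is not central. So there is a norm-one $x_n\in p_nA_n(1-p_n)$, and $\|[p_n,x_n]\|=1$. Therefore
$$[(p_n)]\text{ is central}\iff\{n:p_n\neq0,1\}\in I. \tag{1}$$
In particular, for each $M$ we can choose $\theta(M)\subseteq\mathbb N$ with $\Phi[P_M]=[P_{\theta(M)}]$. Define
$$\Gamma_\Phi=\{(a,b)\in\mathrm{Ball}(A)\times\mathrm{Ball}(B):\Phi[a]=[b]\},$$
$$T(\Phi)=\big\{M:\ \{(a,b)\in\Gamma_\Phi:a=P_Ma\}\text{ is analytic}\big\}.$$

Fix a grid $D$. For $a,c\in D$ and $U\subseteq\mathbb N$ put
$$x_1=P_Ua+(1-P_U)c,\qquad x_2=P_Uc+(1-P_U)a,\qquad x_3=c. \tag{2}$$
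Then $x_i\in D$ and $a=x_1+x_2-x_3$. For fixed $a$, each map $(U,c)\mapsto x_i$ is continuous and open. So preimages of comeager sets under these maps are comeager.

**Lemma 2.1.**

(a) *If $\Gamma_\Phi\cap(G\times\mathrm{Ball}(B))$ is analytic for some comeager $G\subseteq D$, then $\Gamma_\Phi$ is analytic. Likewise, if this holds for a comeager $G\subseteq\prod_{n\in M}D_n$, then $M\in T(\Phi)$.*

(b) *If $\Gamma_\Phi$ is analytic, then $\Phi$ has a continuous lifting on $D$ and a Borel lifting on $\mathrm{Ball}(A)$.*

*Proof.* (a) By (2), $(a,b)\in\Gamma_\Phi$ if and only if there are $(x_i,y_i)\in\Gamma_\Phi$ with $x_i\in G$ such that
$$a-(x_1+x_2-x_3)\in c_I\quad\text{and}\quad b-(y_1+y_2-y_3)\in c_J.$$
This condition is analytic. The same argument works on the coordinates in $M$.

(b) Uniformization gives a Baire measurable lifting $f$ on $D$. Its restriction to some set $G=\bigcap_rO_r$, with each $O_r$ dense open, is continuous.

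Given $a\in D$, build $U$ and $c$ in finite steps, one for each pair $(i,r)$. Suppose they are defined below $n$, so that $x_i\restriction n$ is known. Take the first proper finite extension $w$ of $x_i\restriction n$ whose cylinder lies in $O_r$. Let $c$ equal $w$ on the new coordinates, and put these coordinates in $U$ exactly when $i=2$.

Then $x_1,x_2,x_3$ lie in $G$ and depend continuously on $a$. So $f(x_1)+f(x_2)-f(x_3)$ is a continuous lifting on $D$. Retracting each coordinate radially to the unit ball does not change its class. Composing with a Borel map that rounds each $a_n$ to within $2^{-n}$ in $D_n$ gives a Borel lifting on $\mathrm{Ball}(A)$. ∎

## 3. Proof of Theorem A

### Oracle forcing

Let $\mathbf C=2^{<\mathbb N}$ be Cohen forcing. In forcing extensions, analytic sets are reinterpreted through their codes. We use the following results of Shelah [Sh, Chapter IV]; see also [BM, §4].

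An *oracle* is a sequence $\mathcal O=(\mathcal O_\delta)$ of countable transitive models, indexed by the countable limit ordinals, such that $\{\delta:X\cap\delta\in\mathcal O_\delta\}$ is stationary for every $X\subseteq\omega_1$. Assume $\diamondsuit$. Each oracle determines a strengthening of the ccc, called the $\mathcal O$-cc. For posets of size at most $\aleph_1$ it has the following properties.

**(O1)** Countable posets are $\mathcal O$-cc. A poset $Q$ on $\omega_1$ is $\mathcal O$-cc if, for club many $\delta$, every predense subset of $Q\restriction\delta$ belonging to $\mathcal O_\delta$ is predense in $Q$.

**(O2)** Suppose $\mathbf C$ forces that a given family of $\aleph_1$ analytic sets has empty intersection. Then there is an oracle $\mathcal O$ such that every $\mathcal O$-cc poset forces the same.

**(O3)** Given $\aleph_1$ oracles, there is a single oracle whose chain condition implies all of theirs. If $P$ is $\mathcal O$-cc, there is a $P$-name $\mathcal O^*$ for an oracle such that $P*\dot Q$ is $\mathcal O$-cc whenever $\dot Q$ is forced to be $\mathcal O^*$-cc. A finite support iteration of limit length below $\omega_2$ is $\mathcal O$-cc if all its proper initial segments are.

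Statement (O2) is the omitting types theorem. Its Borel and analytic versions are equivalent, because an analytic set is an intersection of $\aleph_1$ Borel sets whose codes work in every $\omega_1$-preserving extension.

### Destroying one isomorphism

**Proposition 3.1.** *Assume $\diamondsuit$. Let $\mathcal O$ be an oracle, and suppose $\Gamma_\Phi$ is not analytic. After possibly replacing $\Phi$ by $\Phi^{-1}$, there are an $\mathcal O$-cc poset $Q$ of size at most $\aleph_1$, a $Q$-name $\dot x$ for an element of $D$, and analytic sets $\Gamma_\xi\supseteq\Gamma_\Phi$ for $\xi<\omega_1$, such that*
$$Q\times\mathbf C\Vdash\text{ there is no }y\text{ with }(\dot x,y)\in\textstyle\bigcap_\xi\Gamma_\xi .$$

The division into a local and a global case follows [FS]. The poset in Case 1 adapts Shelah's poset for $\mathcal P(\mathbb N)/\mathrm{Fin}$. In both cases, category quantifiers give analytic definitions where [FS] and [Gh] have $\Delta^1_2$ or $\Pi^1_2$ ones. This is what removes the large cardinal.

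*Proof.* **Case 1.** *There is a partition of $\mathbb N$ into finite intervals $K_n$, no infinite union of which is in $T(\Phi)$; or there is such a partition for $\Phi^{-1}$.*

By symmetry, assume the former. Regroup $D$ as $\prod_nC_n$, where $C_n=\prod_{i\in K_n}D_i$. Write $\hat S=\bigcup_{n\in S}K_n$ and $C_S=\prod_{n\in S}C_n$. We regard $C_S$ as a subset of $\mathrm{Ball}(A)$ by padding with zeros.

We construct $a_\xi\in C_{S_\xi}$ for $\xi<\omega_1$. The sets $S_\xi$ will be infinite and almost disjoint, and no finite union of them will be cofinite.

Let $Q_\delta$ consist of the partial functions $q$, with $q(n)\in C_n$, whose graph differs by a finite set from the union of finitely many (possibly no) $a_\xi$ with $\xi<\delta$. Order it by reverse inclusion. For $\delta<\omega_1$ it is countable. Two conditions are compatible exactly when their union is a function.

The sets $[q]=\{x\in D:q\subseteq x\}$, for $q\in Q_\delta$, form a base for a Polish topology $\tau_\delta$ on $D$. A subset of $Q_\delta\times\mathbf C$ is predense exactly when the union of the corresponding sets $[q]\times[s]$ is dense in $(D,\tau_\delta)\times2^{\mathbb N}$.

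**Claim.** *Suppose $Q_\delta$ is constructed. Let $\mathcal D$ be a countable family of predense subsets of $Q_\delta\times\mathbf C$, let $(q,s)\in Q_\delta\times\mathbf C$, and let $h:D\times2^{\mathbb N}\to\mathrm{Ball}(B)$ be Borel. We can choose $S=S_\delta$ disjoint from $\operatorname{dom}q$, and $a=a_\delta\in C_S$, so that:*

(i) *every member of $\mathcal D$ is predense in $Q_{\delta+1}\times\mathbf C$;*

(ii) *for $b$ with $[b]=\Phi[a]$, the set*
$$Z=\{(x,z)\in[q\cup a]\times[s]:P_{\theta(\hat S)}h(x,z)-b\notin c_J\}$$
*is nonmeager in $(D,\tau_{\delta+1})\times2^{\mathbb N}$.*

*Proof of the Claim.* Let $\mathcal E$ be the set of domains of conditions in $Q_\delta$. It contains the finite sets, is closed under finite unions, and consists of coinfinite sets. Give $\mathcal P(\mathbb N)$ the Polish topology with basic open sets
$$\langle E,t\rangle=\{S:S\cap E=t\},\qquad E\in\mathcal E,\quad t\subseteq E\text{ finite}.$$
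Comeager many $S$ are infinite and, for every $E\in\mathcal E$, have $S\cap E$ finite and $S\cup E$ coinfinite. For such $S$ and any $a\in C_S$, every condition of $Q_{\delta+1}$ has an extension of the form $r\cup a\restriction(S\setminus n)$, where $r\in Q_\delta$ and $S\cap\operatorname{dom}r\subseteq n$.

Fix $\Delta\in\mathcal D$, $(r,s')\in Q_\delta\times\mathbf C$ and $n$. Consider the pairs $(S,c)\in\mathcal P(\mathbb N)\times D$, with the product topology on $D$, that satisfy:

> either $S\cap\operatorname{dom}r\not\subseteq n$, or $(r\cup c\restriction(S\setminus n),s')$ is compatible with a member of $\Delta$.

These pairs contain a dense open set. Indeed, take a basic open set $\langle E,t\rangle\times[w]$. We may assume $E\supseteq\operatorname{dom}r$ and $t\subseteq\operatorname{dom}w$. If $t\cap\operatorname{dom}r\not\subseteq n$, the first alternative holds on it. Otherwise choose $(r'',s'')\in\Delta$ compatible with $(r\cup w\restriction(t\setminus n),s')$. Then the second alternative holds on $\langle E\cup\operatorname{dom}r'',t\rangle\times[w]$.

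By the Kuratowski–Ulam theorem, we can fix $S\in\langle\operatorname{dom}q,\emptyset\rangle$ with the properties above, and a dense $G_\delta$ set $G\subseteq C_S$, such that (i) holds for every $a\in G$.

Let $\Omega=\{x'\in C_{\mathbb N\setminus S}:q\subseteq x'\}$. Give it the Polish topology generated by the conditions of $Q_\delta$ whose domains miss $S$. This space does not depend on $a$. For every choice of $a$, the map $x'\mapsto a\cup x'$ is a homeomorphism from $\Omega$ onto $([q\cup a],\tau_{\delta+1})$.

Suppose (ii) fails for every $a\in G$. Then for $a\in G$ and $b\in\mathrm{Ball}(B)$,
$$(a,b)\in\Gamma_\Phi\iff\forall^*(x',z)\in\Omega\times[s]\quad P_{\theta(\hat S)}h(a\cup x',z)-b\in c_J.$$
The right side is analytic. Lemma 2.1(a) gives $\hat S\in T(\Phi)$, contrary to the case assumption. This proves the Claim.

By CH, list all triples $(q,s,h)$ in order type $\omega_1$, each occurring cofinally often. Here $q$ is any partial function with $q(n)\in C_n$, $s\in\mathbf C$, and $h$ is Borel as in the Claim. During the construction we maintain an increasing countable family $\mathcal D$ of sets to be kept predense. Predensity passes to unions at limit stages.

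At stage $\delta$, apply the Claim to the $\delta$-th triple, replacing $q$ by $\emptyset$ if $q\notin Q_\delta$. With $S,a,b,Z$ as in the Claim, put
$$\Gamma_\delta=\{(x,y):P_{\hat S}x-a\notin c_{\mathrm{Fin}}\ \text{ or }\ P_{\theta(\hat S)}y-b\in c_J\}.$$
This set is analytic and contains $\Gamma_\Phi$.

The set $Z$ is coanalytic and nonmeager. So there are $(q',s')\le(q\cup a,s)$ and predense sets $\Delta_i\subseteq Q_{\delta+1}\times\mathbf C$, for $i\in\mathbb N$, such that
$$([q']\times[s'])\cap\bigcap_i\bigcup_{(r,t)\in\Delta_i}[r]\times[t]\subseteq Z. \tag{3}$$
Add the $\Delta_i$ to $\mathcal D$. Statement (3) is $\Pi^1_1$, so it remains true in forcing extensions.

As we go, we identify $Q_\delta$ with the ordinal $\omega(1+\delta)$, coherently in $\delta$. Whenever this ordinal equals $\delta$, we begin stage $\delta$ by adding to $\mathcal D$ the set $\Delta\times\{\emptyset\}$ for every predense $\Delta\subseteq Q_\delta$ in $\mathcal O_\delta$. By (O1), $Q=\bigcup_\delta Q_\delta$ is $\mathcal O$-cc.

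Let $(\dot x,\dot z)$ be the generic pair for $Q\times\mathbf C$. The generic filter is $\{(q,s):q\subseteq\dot x,\ s\subseteq\dot z\}$. By the ccc, every name for an element of $\mathrm{Ball}(B)$ is therefore forced to equal $h(\dot x,\dot z)$ for some ground model Borel map $h$.

Given such an $h$ and any condition $(q,s)$, take a stage $\delta$ with $q\in Q_\delta$ at which $(q,s,h)$ was listed. By (3), the extension $(q',s')$ forces $(\dot x,h(\dot x,\dot z))\notin\Gamma_\delta$. This finishes Case 1.

**Case 2.** *Case 1 fails.*

Let $Q$ be the countable poset of finite initial segments of elements of $D$, with generic $\dot x$. For $Y\in T(\Phi^{-1})$, choose $M$ with $\Phi[P_M]=[P_Y]$, and put
$$\Gamma_Y=\{(x,y):(P_Mx,P_Yy)\in\Gamma_\Phi\}.$$
These sets are analytic, contain $\Gamma_\Phi$, and are invariant under finite changes of $x$. By CH there are at most $\aleph_1$ of them. We show that they are as required.

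If not, there are a condition $(w,s)$ and a Borel map $h$ such that $(w,s)$ forces $(\dot x,h(\dot x,\dot z))\in\Gamma_Y$ for all $Y$. Then for each $Y$, the relation $(x,h(x,z))\in\Gamma_Y$ holds on a comeager subset of $[w]\times[s]$. Modify $h$ so that it first overwrites the beginnings of its arguments by $w$ and $s$. We obtain
$$\forall Y\in T(\Phi^{-1})\quad\forall^*(x,z)\in D\times2^{\mathbb N}\quad(x,h(x,z))\in\Gamma_Y. \tag{4}$$

For $a\in D$ and $\zeta=(U,c,z_1,z_2,z_3)$, use (2) to define the Borel map
$$H(a,\zeta)=h(x_1,z_1)+h(x_2,z_2)-h(x_3,z_3).$$
Fix $(a,b)\in\Gamma_\Phi$ with $a\in D$, and let
$$J'=\{Y\subseteq\mathbb N:\forall^*\zeta\ \ P_Y(H(a,\zeta)-b)\in c_J\}.$$
This set is analytic, contains $\mathrm{Fin}$, and is closed under subsets and finite unions. By (2), (4) and the additivity of $\Phi$, it contains $T(\Phi^{-1})$.

If $\mathbb N\notin J'$, the Jalali-Naini–Talagrand theorem puts us in Case 1. So $\mathbb N\in J'$. It follows that for all $a\in D$ and $b\in\mathrm{Ball}(B)$,
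$$(a,b)\in\Gamma_\Phi\iff\forall^*\zeta\ \ H(a,\zeta)-b\in c_J.$$
By Lemma 2.1(a), $\Gamma_\Phi$ is analytic, a contradiction. ∎

### The iteration

By a preliminary forcing, assume $\diamondsuit$ and $\diamondsuit(E)$, where $E=\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega_1\}$. We build a finite support iteration $(P_\alpha,\dot Q_\alpha)$ of length $\omega_2$, with ccc iterands of size at most $\aleph_1$. Write $V_\alpha$ for the extension by $P_\alpha$. For $\alpha<\omega_2$ it satisfies $\diamondsuit$.

Sequences of separable algebras, analytic ideals and points of the balls are coded by reals. So an isomorphism, together with its parameters, is coded by a set of reals. Along the iteration, enumerate the pairs (condition, nice name for a real) in order type $\omega_2$. Then $\diamondsuit(E)$ guesses initial segments of names for sets of reals.

Suppose that at $\alpha\in E$ the guess evaluates in $V_\alpha$ to an isomorphism whose graph is not analytic. Take $Q_\alpha$, $\dot x$ and $(\Gamma_\xi)$ from Proposition 3.1, for an oracle specified below. In $V_{\alpha+1}$, apply (O2) to the sections $\{y:(x,y)\in\Gamma_\xi\}$ to get an oracle $\mathcal O^\alpha$. We require that $P_\beta/P_{\alpha+1}$ be $\mathcal O^\alpha$-cc for all $\beta$ with $\alpha<\beta<\omega_2$. At all other stages we use Cohen forcing.

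At any stage at most $\aleph_1$ requirements have been made. By (O3), they persist at limits, and they persist at the next step if the iterand satisfies the chain condition of one suitable oracle. That is the oracle to which we apply Proposition 3.1. This is the standard oracle iteration, as in [BM, §4].

Suppose the final model $W$ contains an isomorphism $\Phi$ whose graph is not analytic. For $\alpha\in E\cup\{\omega_2\}$, every real of $V_\alpha$ appears at an earlier stage. So, by the ccc and closing off, there is a ground model club such that for every $\alpha\in E$ in it:

- the first $\alpha$ pairs determine a restriction of the name for $\Gamma_\Phi$ which is a $P_\alpha$-name for $\Gamma_\Phi\cap V_\alpha$;
- $(H(\omega_1)^{V_\alpha},\in,\Gamma_\Phi\cap V_\alpha)\prec(H(\omega_1)^W,\in,\Gamma_\Phi)$, and the parameters of $\Phi$ lie in $V_\alpha$.

Choose such an $\alpha$ at which the guess is correct. By elementarity, $\Gamma_\Phi\cap V_\alpha$ is, in $V_\alpha$, the non-analytic graph of an isomorphism. So it was treated at stage $\alpha$. Replace $\Phi$ by $\Phi^{-1}$ if this was done there.

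By elementarity again, each $\Gamma_\xi$ contains $\Gamma_\Phi$ in $W$. Choose $y$ with $(x,y)\in\Gamma_\Phi$. Then $(x,y)\in\bigcap_\xi\Gamma_\xi$, and $y\in V_\beta$ for some $\beta<\omega_2$. This contradicts the choice of $\mathcal O^\alpha$.

Thus all the graphs are analytic in $W$, and Lemma 2.1(b) gives the liftings.

Finally, $\ell_\infty/c_I$ is the algebra of continuous functions on the Stone space of $\mathcal P(\mathbb N)/I$. So a Boolean isomorphism extends to an isomorphism $\ell_\infty/c_I\to\ell_\infty/c_J$. Using a grid that contains $\{0,1\}^{\mathbb N}$, we get a continuous lifting $(f_m)$ on $\{0,1\}^{\mathbb N}$. Replace each $f_m$ by the indicator of a clopen set that contains $\{|f_m|\ge2/3\}$ and misses $\{|f_m|\le1/3\}$. This gives a continuous lifting into $\mathcal P(\mathbb N)$, and proves Theorem A. ∎

## 4. Proof of Theorem B

Let $J$ be weakly Fubini. Applying the definition to the sets $\{f_m>\varepsilon\}$ gives bounded convergence along $J$:

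**(BC)** If the Borel functions $f_m\ge0$ are uniformly bounded and $\lim_{m\to J}f_m(\zeta)=0$ for every $\zeta$, then $\lim_{m\to J}\int f_m\,d\mu=0$.

We first justify the nonpathological examples. Let $\varphi$ be a lower semicontinuous submeasure which is a supremum of measures. Put $Y=\{n:\mu(Z_n)\ge\varepsilon\}$ and $Y_\zeta=\{n:\zeta\in Z_n\}$. If $\mu(\Omega')>1-\varepsilon/2$, integrating each measure dominated by $\varphi$ over $\Omega'$ gives
$$\varphi(Y\setminus k)\le\frac2\varepsilon\sup_{\zeta\in\Omega'}\varphi(Y_\zeta\setminus k).$$
Choosing $\Omega'$ on which $\varphi(Y_\zeta)$ is bounded shows that $\{Y:\varphi(Y)<\infty\}$ is weakly Fubini. Choosing $\Omega'$ by Egorov's theorem shows the same for $\{Y:\lim_k\varphi(Y\setminus k)=0\}$.

Now let $G=\prod_nU(k(n))$, with Haar measure. Let $(f_m)$ be a Borel lifting of $\Phi$ on $G$. By polar decomposition we may assume that each $f_m(g)$ is unitary. Finitely many times below, we discard a set of indices $m$ belonging to $J$.

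**Step 1: a lifting by representations.** We use a dilation argument of the kind used for Ulam stability in [DOT]. Put
$$\eta_m(g)=\Big(\int\|f_m(xg)-f_m(x)f_m(g)\|^2dx\Big)^{1/2},\qquad\varepsilon_m=\int\eta_m(g)\,dg.$$
By (BC), $\eta_m(g)\to0$ along $J$ for every $g$. By (BC) again, $\varepsilon_m\to0$ along $J$. We may assume $\varepsilon_m<1/8$.

Define an isometry $V:\mathbb C^{l(m)}\to L^2(G,\mathbb C^{l(m)})$ by $(V\xi)(x)=f_m(x)\xi$. Let $R$ be right translation. Then $\|R(g)V-Vf_m(g)\|\le\eta_m(g)$. So the operator $\int R(g)VV^*R(g)^*dg$ commutes with $R$ and is within $2\varepsilon_m$ of $VV^*$.

Its spectral projection $E$ for $[1/2,1]$ commutes with $R$ and is within $4\varepsilon_m$ of $VV^*$. The polar part $W$ of $EV$ is an isometry onto the range of $E$, and $\|W-V\|\le8\varepsilon_m$. Thus $\rho_m(g)=W^*R(g)W$ is a continuous unitary representation, and
$$\|\rho_m(g)-f_m(g)\|\le\eta_m(g)+16\varepsilon_m.$$
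Hence $(\rho_m)$ lifts $\Phi$ on all of $G$.

**Step 2: irreducibility.** When $\rho_m$ is reducible, let $p_m\ne0,1$ be a projection commuting with it. Otherwise let $p_m=0$. Since unitaries span and $\Phi$ is onto, $[(p_m)]$ is central. By (1), we may assume that every $\rho_m$ is irreducible.

**Step 3: weights.** Let $\mathcal B$ be the disjoint union of the standard bases of the spaces $\mathbb C^{k(n)}$. The weights of $\rho_m$ on the diagonal torus are finitely supported functions $w:\mathcal B\to\mathbb Z$. Write $w(S)=\sum_{e\in S}w(e)$.

For $\lambda\in\mathbb T$ and $S\subseteq\mathcal B$, let $t=t_{\lambda,S}$ be the diagonal unitary equal to $\lambda$ on $S$ and to $1$ elsewhere. It satisfies $(t-1)(t-\lambda)=0$. Since $\Phi$ is a unital algebra homomorphism, (BC) lets us assume
$$\int\|\rho_m(\lambda1)-\lambda\|\,d\lambda<1,\qquad\iint\|(\rho_m(t)-1)(\rho_m(t)-\lambda)\|\,d\lambda\,dS<\tfrac14,$$
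where $S$ is chosen by fair coin tosses.

A nonzero Laurent polynomial with integer coefficients has $L^1(\mathbb T)$-norm at least $1$. So every weight $w$ of $\rho_m$ satisfies
$$w(\mathcal B)=1\quad\text{and}\quad\Pr\big(w(S)\notin\{0,1\}\big)<\tfrac14.$$

If $w$ had a negative entry, it would also have a positive one. After fixing $S$ off these two places, the four remaining choices give at least three distinct values of $w(S)$. The probability above would then be at least $1/4$. So every weight is a coordinate vector.

The continuous representation $\rho_m$ factors through finitely many factors of $G$. By the highest weight theorem, it is equivalent to the standard representation of a single factor $h(m)$. Thus $\rho_m(g)=u_mg_{h(m)}u_m^*$ for a unitary $u_m$. By linearity, $a\mapsto(u_ma_{h(m)}u_m^*)_m$ lifts $\Phi$.

**Step 4: injectivity of $h$.** Since $\Phi$ is onto and $J$ is analytic, (1) and uniformization give a measurable map $Y\mapsto M(Y)$ on $\mathcal P(\mathbb N)$ with $h^{-1}[M(Y)]\triangle Y\in J$. It is Borel on a Borel set of full coin-tossing measure. By the weak Fubini property, we may assume that
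$$\Pr\big(1_Y(m)\ne1_{M(Y)}(h(m))\big)<\tfrac14$$
for every remaining $m$.

If $h(m)=h(m')$ for distinct remaining $m,m'$, then $\Pr(1_Y(m)\ne1_Y(m'))<1/2$, which is false. So $h$ is injective on the remaining indices.

Since $\Phi$ is injective, $M\in I$ if and only if $h^{-1}[M]\in J$. In particular, the complement of the range of $h$ is in $I$. ∎

## 5. Proof of Theorem C

We build a bijection $F$ of a power set which acts on each small piece by a permutation. The permutation depends on the part of the input lying in earlier layers. The sets on which $F$ fails to be a homomorphism are declared small, as in Farah's construction of pathological homomorphisms [F1, §§1.8–1.9]. A Ramsey argument then shows that no point map can replace $F$.

### The finite construction

Fix $k\ge1$. Let $m=2^{3k}+1$, and write $[m]=\{1,\dots,m\}$. Choose $N$ so that every colouring of pairs from $[N]$ with $2^{(3k+1)^2(3k+3)+2}$ colours has a homogeneous set of size $m\cdot m!$.

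We construct disjoint finite *layers* $X_0,\dots,X_{3k+1}$, with union $X$. Write $X_{<j}=\bigcup_{i<j}X_i$. Given $X_{<j}$, list all pairs $u=(g,\alpha)$ of functions
$$g:\mathcal P(X_{<j})\to\mathrm{Sym}(m),\qquad\alpha:[N]\to\mathcal P([m]).$$
For each $u$ in turn, create a new *block*, also called $u$. It consists of $kNr_u+1$ disjoint copies of $[m]$, called *fibres*. Here $r_u$ is one more than the number of points created before this block. The layer $X_j$ is the union of these blocks. When the construction is repeated below, $r_u$ also counts the points of all earlier repetitions.

For $W\subseteq X$ and a fibre $v$, let $W_v\subseteq[m]$ be the trace of $W$ on $v$. Define $F:\mathcal P(X)\to\mathcal P(X)$ and sets $R_1,\dots,R_N\subseteq X$ as follows. For $v$ in the block $(g,\alpha)$ of layer $j$, let
$$F(W)_v=g(W\cap X_{<j})[W_v],\qquad(R_l)_v=\alpha(l).$$
The map $F$ is a bijection, since $W$ can be recovered layer by layer. It fixes every union of fibres.

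We use two kinds of unions of fibres.

- The *test set* $T(W_1,W_2,W_3)$ is the union of the fibres $v$ for which no single $\sigma\in\mathrm{Sym}(m)$ satisfies $F(W_i)_v=\sigma[(W_i)_v]$ for $i=1,2,3$.
- A *thin set* is a union of fibres containing at most $r_u$ fibres from each block $u$.

Let $\varphi(W)$ be the least number of sets needed to cover $W$, chosen among the test sets, the thin sets and the sets $R_l$. Define $\psi(W)$ in the same way, with $F(R_l)$ in place of $R_l$. Both are finite submeasures on $X$.

**Lemma 5.1.** *The map $F$ preserves binary unions and complements up to an error of $\psi$-value at most $1$. Moreover, $\psi(F(W))\le2\varphi(W)$ and $\varphi(W)\le2\psi(F(W))$.*

*Proof.* Outside $T(W_1,W_2,W_3)$, a Boolean relation among the $W_i$ holds on a fibre exactly when it holds there among the $F(W_i)$. So both $F$ and $F^{-1}$ preserve binary unions, complements and inclusions up to one test set.

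The map $F$ sends the generators of $\varphi$ onto the generators of $\psi$. If $W\subseteq G_1\cup\dots\cup G_r$, then $F(W)$ is covered by the sets $F(G_i)$ together with $r$ test sets. The same argument applies to $F^{-1}$. ∎

**Lemma 5.2.** *If $h:X\to X$ maps each block into itself, then $\psi(h^{-1}[R_i])>k$ for some $i\in[N]$.*

*Proof.* Suppose not. For each $i$, fix a cover of $h^{-1}[R_i]$ consisting of $k$ test sets, $k$ thin sets, and the sets $F(R_l)$ for $l\in\Lambda_i$, where $|\Lambda_i|\le k$. List the arguments of these test sets as $W_{i,1},\dots,W_{i,3k}$, and put $W_{i,0}=R_i$. Write $W\equiv_jW'$ if $W\cap X_{<j}=W'\cap X_{<j}$.

*Homogenizing.* Colour a pair $i<i'$ by the set
$$\{(c,c',j):c,c'\le3k,\ j\le3k+2,\ W_{i,c}\equiv_jW_{i',c'}\},$$
together with the truth values of $i\in\Lambda_{i'}$ and $i'\in\Lambda_i$. Let $H$ be homogeneous of size $m\cdot m!$. Since $|H|>k+1$, both truth values are false on $H$. Thus
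$$\Lambda_i\cap H\subseteq\{i\}\quad\text{for }i\in H. \tag{5}$$

Let $K_j$ be the set of those $c$ for which $W_{i,c}\cap X_{<j}$ does not depend on $i\in H$. We claim:
$$\text{if }i\ne i'\text{ are in }H\text{ and }W_{i,c}\equiv_jW_{i',c'},\text{ then }c,c'\in K_j. \tag{6}$$
By symmetry assume $i<i'$. For $i_1<i_2<i_3$ in $H$, homogeneity gives
$$W_{i_1,c}\equiv_jW_{i_3,c'}\equiv_jW_{i_2,c}\qquad\text{and}\qquad W_{i_2,c'}\equiv_jW_{i_1,c}\equiv_jW_{i_3,c'}.$$
One more application of homogeneity proves (6).

*Choosing a layer.* The sets $R_i\cap X_0$ are distinct, so $K_1\subseteq\{1,\dots,3k\}$. The chain $K_1\supseteq\dots\supseteq K_{3k+2}$ has $3k+1$ inclusions, of which at most $3k$ are strict. Fix $j\in\{1,\dots,3k+1\}$ with $K_j=K_{j+1}$, and call this set $K$. Note that $0\notin K$.

*Choosing a block.* Fix a bijection $i\mapsto(\sigma_i,p_i)$ from $H$ onto $\mathrm{Sym}(m)\times[m]$. Let $\alpha(i)=\{p_i\}$ for $i\in H$, and $\alpha(l)=\emptyset$ for $l\notin H$. Put
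$$g(W_{i,c}\cap X_{<j})=\sigma_i\qquad(i\in H,\ c\notin K),$$
and let $g$ take the value $\mathrm{id}$ elsewhere. By (6), $g$ is well defined, and $g(W_{i,c}\cap X_{<j})=\mathrm{id}$ for $i\in H$ and $c\in K$. Let $u$ be the block $(g,\alpha)$ of layer $j$.

*Choosing a point.* The block $u$ has more than $kNr_u$ fibres. So it has a fibre $v$ that misses all the thin sets in all our covers.

For $c\in K=K_{j+1}$, the trace $t_c=(W_{i,c})_v$ does not depend on $i\in H$. Since $m>2^{3k}$, there are distinct $q,q'\in[m]$ that belong to exactly the same sets $t_c$.

Let $y$ be the point $q$ of the fibre $v$. Then $h(y)$ is a point $p$ of some fibre of $u$. One of the identity and the transposition $(q\,q')$ does not send $p$ to $q$; call it $\sigma$. It maps each $t_c$ onto itself. Choose $i\in H$ with $(\sigma_i,p_i)=(\sigma,p)$.

Since $\alpha(i)=\{p\}$, we have $y\in h^{-1}[R_i]$. But $y$ lies in no member of the $i$-th cover:

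- It is in none of the thin sets, by the choice of $v$.
- It is in none of the test sets, because $F(W_{i,c})_v=\sigma[(W_{i,c})_v]$ for every $c$. For $c\notin K$ this is the definition of $g$. For $c\in K$ both sides equal $t_c$.
- It is not in $F(R_l)$ for $l\in\Lambda_i\setminus\{i\}$, because $\alpha(l)=\emptyset$ by (5).
- It is not in $F(R_i)$, because $0\notin K$ gives $F(R_i)_v=\{\sigma(p)\}$, and $\sigma(p)\ne q$.

This is a contradiction. ∎

### The ideals

Perform the construction successively for $k=2^n$, $n=0,1,\dots$. This gives disjoint *stages* $X^n$, with maps $F_n$, submeasures $\varphi_n,\psi_n$ and sets $R^n_l$. Identify $\bigcup_nX^n$ with $\mathbb N$, and order all blocks by their time of creation. Define
$$F(W)=\bigcup_nF_n(W\cap X^n),$$
$$\varphi(W)=\sum_n2^{-n}\varphi_n(W\cap X^n),\qquad\psi(W)=\sum_n2^{-n}\psi_n(W\cap X^n).$$
Let $I=\{W:\varphi(W)<\infty\}$ and $J=\{W:\psi(W)<\infty\}$.

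These families contain $\mathrm{Fin}$, and they are $F_\sigma$ by lower semicontinuity. They are P-ideals: given countably many members, remove a finite set from the $i$-th to make its submeasure less than $2^{-i}$, and take the union. Lemma 5.2 with $h=\mathrm{id}$ gives $\psi_n(X^n)>2^n$, so $J$ is proper. By Lemma 5.1, so is $I$.

The map $F$ is a homeomorphism of $\mathcal P(\mathbb N)$. By Lemma 5.1, it preserves unions and complements modulo $J$, and $W\in I$ if and only if $F(W)\in J$. So it lifts an isomorphism $\Phi:\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$. This proves part 1.

For a partial map $h$ on $\mathbb N$, let $E_\downarrow$ be the set of points that $h$ sends to an earlier block. Let $E_\uparrow$ be the set of points that it sends to a later block.

**Lemma 5.3.** *There is no map $h:\mathbb N\setminus C\to\mathbb N$ such that $C\in J$, $E_\downarrow\in J$, and $h^{-1}[W]\in J$ for all $W\in I$.*

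*Proof.* Suppose $h$ is such a map. The set $h[E_\uparrow]$ has fewer than $r_u$ points in each block $u$. So it is covered by one thin set in each stage, and it belongs to $I$. Hence $E_\uparrow\in J$.

Redefine $h$ to be the identity on $C\cup E_\downarrow\cup E_\uparrow$, which is in $J$. Now $h$ maps every block into itself, and preimages of sets in $I$ are still in $J$.

By Lemma 5.2, choose $i_n$ with $\psi_n(h^{-1}[R^n_{i_n}])>2^n$. The set $W=\bigcup_nR^n_{i_n}$ has $\varphi(W)\le2$, while $\psi(h^{-1}[W])=\infty$. This is a contradiction. ∎

**Proof of part 2.** If $h$ is injective, then $E_\downarrow$ has fewer than $r_u$ points in each block $u$, so $E_\downarrow\in J$. A Rudin–Keisler isomorphism would therefore contradict Lemma 5.3.

**Proof of part 3.** Suppose $\Lambda:\mathcal P(\mathbb N)\to\mathcal P(\mathbb N)$ lifts $\Phi$ and preserves $\emptyset$, finite unions and finite intersections. Then $\mathbb N\setminus\Lambda(\mathbb N)\in J$. For $y\in\Lambda(\mathbb N)$, the family $\mathcal U_y=\{W:y\in\Lambda(W)\}$ is an ultrafilter. Let $Y$ be the set of $y$ for which it is nonprincipal.

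We claim that $Y\in J$. Otherwise, group the stages into consecutive finite unions $L_i$ with $\psi(Y\cap L_i)\ge1$. There is an uncountable almost disjoint family of infinite unions of the $L_i$. Each $\mathcal U_y$ with $y\in Y$ contains at most one member of this family, so some member $L$ lies in none of them. Since $F(L)=L$, the set $F(L)\setminus\Lambda(L)$ contains $Y\cap L\notin J$. This contradicts the fact that $F$ and $\Lambda$ both lift $\Phi$.

So $\mathcal U_y$ is principal, say at $h(y)$, for all $y$ outside some $C\in J$. Then
$$h^{-1}[W]\triangle F(W)\in J\quad\text{for every }W\subseteq\mathbb N. \tag{7}$$
In particular, $h^{-1}[W]\in J$ for all $W\in I$.

Now construct a set $W$ block by block. On reaching a block, we already know $W$ on all earlier blocks. Hence we know the permutation by which $F$ acts on the fibres of the current block. So we can choose $W$ on this block in such a way that each of its points $y\in E_\downarrow$ satisfies
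$$y\in F(W)\iff h(y)\notin W.$$
By (7), $E_\downarrow\in J$. This contradicts Lemma 5.3, so no such $\Lambda$ exists.

By Stone duality, $\Phi$ extends to an isomorphism $\tilde\Phi:\ell_\infty/c_I\to\ell_\infty/c_J$. Binary expansions express each $a$ in the unit ball as $\sum_j\lambda_jP_{M_j(a)}$, with fixed absolutely summable scalars $\lambda_j$ and Borel maps $M_j$. Then $a\mapsto\sum_j\lambda_jP_{F(M_j(a))}$ is a Borel lifting of $\tilde\Phi$. A \*-homomorphism lifting would restrict on projections to a map $\Lambda$ as above, so there is none.

Finally, $I\oplus J$ is an $F_\sigma$ P-ideal on $\mathbb N\sqcup\mathbb N$. Its quotient has the automorphism $(a,b)\mapsto(\tilde\Phi^{-1}b,\tilde\Phi a)$. If a \*-homomorphism $\Theta$ lifted it, the second coordinate of $a\mapsto\Theta(a,0)$ would be a \*-homomorphism lifting $\tilde\Phi$. This proves Theorem C. ∎
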